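\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\va}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Classification of Entire Solutions of the Spacelike Mean Curvature Flow in Minkowski Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} We classify all entire spacelike solutions of the mean curvature flow in Minkowski space, with no assumption on completeness, curvature or behavior at infinity. A solution is determined by its initial hypersurface and its trace at null infinity. We characterize the traces that occur, the main requirement being an integral condition of Osgood type. We deduce that mean convex ancient solutions are convex and that translating solitons of any velocity are convex or concave. We also classify the ancient solutions whose speed has a positive lower bound.

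\section{Introduction and Main Results}

Let $\R^{n,1}$, $n\ge1$, be Minkowski space, with points $X=(x,x_{n+1})$ and quadratic form
$$Q(X)=\ip XX=|x|^2-x_{n+1}^2 .$$
An entire spacelike hypersurface is the graph of a smooth function $f:\R^n\to\R$ with $|Df|<1$. We write $\nu$ for its future unit normal and $H$ for its mean curvature. A function $f$, smooth or not, is called {\sl acausal} if $|f(x)-f(y)|<|x-y|$ whenever $x\ne y$.

The spacelike graphs $M_t$ of functions $u(\cdot,t)$ move by the {\sl mean curvature flow} $\partial_tX=H\nu$, up to reparametrization, exactly when
\begin{equation}\label{mcf}
u_t=\Big(\delta_{ij}+\frac{u_iu_j}{1-|Du|^2}\Big)u_{ij},\qquad |Du|<1 .
\end{equation}
By an {\sl entire flow} on a time interval $I$ we mean a continuous function on $\R^n\times I$ which is acausal at each time and is a smooth solution of \eqref{mcf} for $t>\inf I$. It is {\sl ancient} if $I=(-\infty,T)$.

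Ecker and Huisken \cite{EH} used flows of this kind to construct slices of prescribed mean curvature. Ecker \cite{E} proved that entire spacelike initial hypersurfaces admit a solution for all time, and Lambert and Lotay \cite{LL} extended his theorem to every codimension. Their solutions stay within $\sqrt{2nt}$ of the initial graph.

There are other solutions. A {\sl translating soliton} with velocity $E\in\R^{n,1}$ is a hypersurface with $H=-\ip\nu E$. For $E=(0,1)$ it corresponds to the flow $u=f(x)+t$, where
\begin{equation}\label{sol}
{\rm div}\Big(\frac{Df}{\sqrt{1-|Df|^2}}\Big)=\frac1{\sqrt{1-|Df|^2}}\quad\hbox{in }\R^n .
\end{equation}
Ecker \cite{E} constructed such solitons and proposed them as a tool for studying spacetimes near null infinity. Jian \cite{J} analyzed the radial solution and the blow-downs of convex solutions, and Ding \cite{D} constructed convex solutions with prescribed blow-down. These solitons show that the Cauchy problem for \eqref{mcf} is not uniquely solvable, as is pointed out in \cite{LL}. Our purpose is to find all of its solutions.

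The missing data lie at null infinity. We define the {\sl trace} $(a_u,b_u)$ of $u$ by
\begin{equation}\label{trace}
a_u(\theta,t)=\inf_{x}\big(u(x,t)-\theta\cdot x\big),\qquad
b_u(\theta,t)=\sup_{x}\big(u(x,t)-\theta\cdot x\big)
\end{equation}
for $\theta\in S^{n-1}$. It records the null hyperplanes that lie below and above $M_t$. For any pair of functions $a:S^{n-1}\times I\to[-\infty,\infty)$ and $b:S^{n-1}\times I\to(-\infty,\infty]$, put
$$V^-(x,t)=\sup_\theta\big(\theta\cdot x+a(\theta,t)\big),\qquad V^+(x,t)=\inf_\theta\big(\theta\cdot x+b(\theta,t)\big).$$
We write $V^\pm_u$ when the pair is the trace of $u$. The region between $V_u^-(\cdot,t)$ and $V_u^+(\cdot,t)$ is the domain of dependence of $M_t$; see \cite{BSS}. We call $(a,b)$ {\sl admissible} if both $(a,b)$ and $(-b,-a)$ satisfy the following conditions.

\begin{itemize}
\item[(A1)] $a$ is upper semicontinuous, and $V^-<V^+$ everywhere.
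\item[(A2)] If $s<t$ and $b=+\infty$ on $(S^{n-1}\setminus\{\theta\})\times[s,t]$, then $a(\theta,s)\le a(\theta,t)$.
\item[(A3)] If $s<t$ and $V^-(x,t)>-\infty$, then
\begin{equation}\label{osg}
\int_s^t\frac{d\tau}{\big(V^-(x,t)-\max_{[s,\tau]}V^-(x,\cdot)\big)_+}=\infty ,
\end{equation}
with the conventions $1/0=\infty$ and $1/\infty=0$.
\end{itemize}

\begin{theorem}\label{T1}
Let $0<T\le\infty$. The trace of every entire flow on $[0,T)$ is admissible. Conversely, let $u_0$ be acausal, and let $(a,b)$ be an admissible pair on $[0,T)$ which equals the trace of $u_0$ at $t=0$. Then there is exactly one entire flow on $[0,T)$ with initial value $u_0$ and trace $(a,b)$. It depends monotonically on $(u_0,a,b)$.
\end{theorem}

For example, take $u_0=0$, $b=+\infty$ and $a(\theta,t)=\alpha(t)$, where $\alpha$ is finite and continuous for $t>0$ and $\alpha(t)\to\alpha(0)=-\infty$ as $t\to0$. There is a flow with these data if and only if $\alpha$ is nondecreasing and
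$$\int_0^t\frac{d\tau}{\alpha(t)-\alpha(\tau)}=\infty\quad\hbox{for every }t>0 .$$
Thus even a hyperplane has an infinite-dimensional family of evolutions. The behavior $\alpha(t_0)-\alpha(\tau)=(t_0-\tau)|\log(t_0-\tau)|^p$ as $\tau\uparrow t_0$ is possible for $p\le1$. For $p>1$ it would force $M_{t_0}$ to contain a null ray.

The elliptic counterpart of Theorem \ref{T1} is the classification of entire hypersurfaces of constant mean curvature by their domains of dependence. It was begun by Treibergs and by Choi and Treibergs \cite{T,CT}, and completed by Bonsante, Seppi and Smillie \cite{BSS}, whose null support function is our $-a_u$. The closest parabolic results we know are those of Rodr\'\i guez and V\'azquez \cite{RV1,RV2} on very fast diffusion in one space dimension. There uniqueness also fails, and for integrable data it is restored by prescribing locally bounded fluxes at infinity.

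Jian \cite{J} asked whether every solution of \eqref{sol} is convex, and Ding \cite{D} repeated the question. Theorem \ref{T1} lets us settle the corresponding question for all ancient flows.

\begin{theorem}\label{T2}
{\rm (i)} Let $u$ be an entire flow on $[0,T)$ such that $b_u$ is independent of $t$, for instance $b_u\equiv+\infty$. Then the principal curvatures of $M_t$ are at least $-1/\sqrt{2t}$.

{\rm (ii)} For an ancient entire flow the following are equivalent: every $M_t$ is convex; $H\ge0$ everywhere; no $M_t$ lies below a null hyperplane.

{\rm (iii)} Every entire spacelike translating soliton is convex or concave, whether its velocity is timelike, null or spacelike. In particular, every solution of \eqref{sol} is convex.
\end{theorem}

Convexity was obtained by Spruck and Xiao \cite{SX} for uniformly spacelike downward solitons of the flow with a forcing term; see also \cite{A}. In Euclidean space, entire translating graphs need not be convex when $n\ge8$ \cite{DPW}. The conditions in (ii) are not automatic: the ancient flow $\sinh u=e^t\sinh x_1$, $t<0$, is neither convex nor concave. Explicit solutions of this type are studied in \cite{H}.

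Our last result describes a large class of ancient flows by the trace alone.

\begin{theorem}\label{T3}
Let $c>0$ and $0<T\le\infty$. The map $U\mapsto a_U$ is a bijection from the entire flows on $(-\infty,T)$ with $U_t\ge c$ onto the functions $a$ with the following properties: the pair $(a,+\infty)$ is admissible, $a(\theta,t)-ct$ is nondecreasing in $t$, and each $a(\cdot,t)$ is finite at two or more points.

Moreover, if an entire flow $u$ on $[0,T)$ has the same trace as such a $U$, and $|u-U|\le m$ at $t=0$, then
\begin{equation}\label{rate}
\sup_x|u(x,t)-U(x,t)|\le\frac mc\sqrt{\frac{2n}t}\qquad\hbox{for }m/c<t<T .
\end{equation}
\end{theorem}

The solutions of \eqref{sol} are the special case $a=a_0(\theta)+t$. Convergence to translating solitons for certain strictly convex initial data was studied in \cite{QWW}. Without a lower bound on the speed, the trace does not determine an ancient flow: the convex flows $\sinh u=e^t\cosh x_1$ and $u=\log(2\cosh x_1)+t$ have the same trace.

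Section 2 contains two barriers, a comparison principle and a gradient estimate. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections 3, 4 and 5, respectively.

\section{Barriers and a priori estimates}

We first fix notation and collect elementary facts. Let $e=(0,1)$, and let $J^+(p)$ and $J^-(p)$ be the closed solid future and past cones of $p$. A point $(y,c)$ is {\sl below} a function $f$ if $c\le f(y)$, and a set is below $f$ if all its points are. If $f$ is 1-Lipschitz and $p$ is below $f$, then so is $J^-(p)$. The {\sl reflection} $u\mapsto-u(-x,t)$ preserves \eqref{mcf} and replaces the trace $(a,b)$ by $(-b,-a)$, so each statement below has a reflected form.

Suppose that $a$ is upper semicontinuous. Then the supremum defining $V^-$ is attained, $V^-$ is upper semicontinuous, and $V^-(\cdot,t)$ is either convex and 1-Lipschitz or identically $-\infty$. Since $V^-(r\theta,t)-r=\max_{\theta'}\big(a(\theta',t)-r(1-\theta\cdot\theta')\big)$, for each compact interval $J$ we have
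\begin{equation}\label{rec}
\lim_{r\to\infty}\max_{t\in J}\big(V^-(r\theta,t)-r\big)=\max_{t\in J}a(\theta,t).
\end{equation}
If $V^-\le V^+$, then, since nonparallel hyperplanes cross,
\begin{equation}\label{par}
a(\theta,t)>-\infty\ \hbox{ and }\ b(\theta',t)<\infty\quad\hbox{imply}\quad\theta=\theta' .
\end{equation}

Now let $u$ be continuous, and 1-Lipschitz in $x$. Then $a_u$ is upper semicontinuous. From $u(y+r\theta,t)\le u(x,t)+|y+r\theta-x|$ we see that
\begin{equation}\label{ray}
u(y+r\theta,t)-r\ \hbox{ decreases to }\ \theta\cdot y+a_u(\theta,t)\quad\hbox{as }r\to\infty .
\end{equation}
If $u(\cdot,t)$ is acausal, the decrease is strict, and so $V_u^-<u<V_u^+$ at time $t$. If $V^-_u(y,\cdot)<c$ on a compact interval $J$, then \eqref{ray} and the compactness of $S^{n-1}\times J$ give $\va,\rho>0$ such that
\begin{equation}\label{dini}
u(x,t)\le c-\va+|x-y|\qquad\hbox{for }|x-y|\ge\rho,\ t\in J .
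\end{equation}

Along the normal motion put $\Box=\partial_t-\Delta_{M_t}$, and let $A=(h^i_j)$ be the shape operator. The standard evolution equations \cite{EH,E} are
\begin{equation}\label{evo}
\Box X=0,\qquad \Box Q(X)=-2n,\qquad \Box\nu=-|A|^2\nu,\qquad \Box h^i_j=-|A|^2h^i_j .
\end{equation}

Equation \eqref{mcf} is uniformly parabolic where $|Du|\le\lambda<1$. We use the following consequences of the classical theory \cite{LSU}. Solutions with $|Du|\le\lambda$ satisfy interior estimates for all derivatives. Every $\lambda$-Lipschitz function $f$ is the initial value of an entire flow $S_tf$, $t\ge0$, which remains $\lambda$-Lipschitz. This flow is smooth up to $t=0$ over any open set on which $f$ is smooth. If the derivatives of $f$ of every positive order are bounded, then so are those of $S_tf$, uniformly in $t$.

Our first barrier is the expanding hyperboloid, as in \cite{E}. The trace tells us when it may be used.

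\begin{lemma}\label{hyp}
Let $u$ be an entire flow on $[s,t]$. If $u(y,s)\le c$, and $V_u^-(y,\cdot)\le c$ on $[s,t]$, then
\begin{equation}\label{hb}
u(x,t)\le c+\sqrt{|x-y|^2+2n(t-s)}\qquad\hbox{for all }x .
\end{equation}
\end{lemma}

\begin{proof}
For $\va>0$ the function $c+\va+\sqrt{|x-y|^2+2n(\tau-s)+\va}$ of $(x,\tau)$ solves \eqref{mcf}. It exceeds $u$ at time $s$. By \eqref{dini} it exceeds $u$ outside a fixed ball for all $\tau\in[s,t]$. Apply the maximum principle on that ball and let $\va\to0$.
\end{proof}

Next we compare two arbitrary entire flows. As in the elliptic case \cite{BSS}, we estimate the Lorentzian distance between them, here by a two-point maximum principle of the kind surveyed in \cite{An}. In Section 5 we shall need time intervals of different lengths. The resulting error term has the same form as in Kuwada's estimate for heat flows \cite{K}.

\begin{lemma}\label{comp}
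Let $u$ and $w$ be entire flows on $[s,t]$ and $[s',t']$, and let $\phi:[s,t]\to[s',t']$ be the increasing affine bijection. Suppose that $u(\cdot,s)\le w(\cdot,s')$ and that
$$a_u(\cdot,\tau)\le a_w(\cdot,\phi(\tau)),\qquad b_u(\cdot,\tau)\le b_w(\cdot,\phi(\tau))\qquad\hbox{for }\tau\in[s,t].$$
Then $u(\cdot,t)\le w(\cdot,t')+\sqrt{2n}\,\big|\sqrt{t-s}-\sqrt{t'-s'}\big|$.
\end{lemma}

\begin{proof}
We may assume $s=s'=0$ and $\phi(\tau)=\gamma^2\tau$ with $\gamma>0$. Put $\hat w(\cdot,\tau)=w(\cdot,\gamma^2\tau)$, and let $M_\tau$ and $\hat M_\tau$ be the graphs of $u$ and $\hat w$. Consider
$$\Phi=Q(X-Y)+2n(1-\gamma)^2\tau$$
on the closed set $\Omega=\{(X,Y,\tau):X\in M_\tau,\ Y\in\hat M_\tau,\ X\in J^+(Y)\}$. It suffices to prove $\Phi\ge0$, since we may then take $X$ and $Y$ on a vertical line.

We first show that $\Phi$ is bounded below. Let $(X,Y,\tau)\in\Omega$ with $Q(X-Y)<0$, and let $p=(y,c)$ be the midpoint of $X$ and $Y$. Then $\hat w(y,\tau)<c<u(y,\tau)$. Since $u\le\hat w$ initially, there is a last time $\sigma<\tau$ at which $u(y,\sigma)=c$ or $\hat w(y,\sigma)=c$. At the point $y$ and at times in $[\sigma,\tau]$ we have
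$$V_u^-\le V_{\hat w}^-\le\hat w\le c\le u\le V_u^+\le V_{\hat w}^+ .$$
If $u(y,\sigma)=c$, Lemma \ref{hyp} gives $Q(X-p)\ge-2nt$. If $\hat w(y,\sigma)=c$, its reflected form gives $Q(Y-p)\ge-2n\gamma^2t$. In both cases $Q(X-Y)\ge-8n(1+\gamma^2)t$.

The set $\{\Phi<0\}\subset\Omega$ is open among all triples with $X\in M_\tau$ and $Y\in\hat M_\tau$. Hence the set of times at which $\Phi\ge0$ is closed, and it contains $0$. Let $\tau_0<t$ be such a time. It is enough to prove $\Phi\ge0$ on some interval $J=[\tau_0,\tau_1]$ with $\tau_1>\tau_0$.

Fix $p=(y,c)\in M_{\tau_0}$ and $q\in\hat M_{\tau_0}$. By semicontinuity, $V_u^-(y,\cdot)<c<V^+_u(y,\cdot)$ on $J$ if $J$ is short. By \eqref{dini} and its reflection, $Q(X-p)\to\infty$ as $X\to\infty$ in $M_\tau$, uniformly for $\tau\in J$. The same holds for $Q(Y-q)$. Thus, for a suitable constant $C$, the function
$$\Psi=Q(X-p)+Q(Y-q)+(2n+2n\gamma^2+1)\tau+C$$
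is positive and proper. Suppose that $\Phi$ is negative at some time in $J$. For small $\va>0$, the function $\Phi+\va\Psi$ then attains a negative minimum over $\Omega\cap\{\tau\in J\}$. At the minimum point $\tau>\tau_0$ and $X-Y$ is timelike, so the constraint $X\in J^+(Y)$ holds at all nearby pairs.

The tangent spaces at $X$ and $Y$ share an $(n-1)$-dimensional subspace, whose orthogonal complement is a Lorentz plane. They therefore have orthonormal bases $(e_i)$ and $(f_i)$ with $e_i=f_i$ for $i\ge2$ and $\ip{e_1}{f_1}\ge1$. Let $\mathcal L$ be the $\tau$-derivative along the two normal motions, minus the sum over $i$ of the second derivatives along the pairs of geodesics with velocities $(e_i,\gamma f_i)$. Then $\mathcal LX=\mathcal LY=0$. Consequently $\mathcal L\Psi=1$ and
$$\mathcal L\Phi=2n(1-\gamma)^2-2\sum_iQ(e_i-\gamma f_i)=4\gamma\big(\ip{e_1}{f_1}-1\big)\ge0 .$$
But $\mathcal L(\Phi+\va\Psi)\le0$ at the minimum, a contradiction.
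\end{proof}

The second barrier starts from the union of two past cones. It shows how fast the crease between them is pushed to the future. Throughout, $N=4n+1$.

\begin{lemma}\label{two}
To points $q,q'$ with $Q(q'-q)>0$ one can assign closed sets $K_\tau=K_\tau(q,q')$, $\tau\ge0$, compatibly with translations, so that the following hold.

{\rm (i)} $K_0=J^-(q)\cup J^-(q')$, and every point of $K_\tau$ lies in $J^-(p)$ for some $p$ on the segment $[q,q']$.

{\rm (ii)} $K_\tau$ contains every $X\in J^-\big(\frac{q+q'}2\big)$ such that
\begin{equation}\label{prod}
\big(Q(X-q)+N\tau\big)\big(Q(X-q')+N\tau\big)\le\tau\,Q(q'-q).
\end{equation}

{\rm (iii)} If $f$ is $\lambda$-Lipschitz with $\lambda<1$, and $K_\sigma$ is below $f$, then $K_{\sigma+t}$ is below $S_tf$ for all $t\ge0$.
\end{lemma}

\begin{proof}
After an isometry preserving the time orientation, $q$ and $q'$ are the points $(\mp l,0,\dots,0)$. Write $x=(x_1,x')$ and set
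$$\rho=\sqrt{x_1^2+\tau},\qquad \beta=-\sqrt{(\rho-l)^2+|x'|^2+4n\tau},\qquad K_\tau=\{x_{n+1}\le\beta\}.$$
Then $-\beta$ is at least the distance from $x$ to the segment, and at $\tau=0$ it is the distance to the nearer endpoint. This gives (i). Let
$$G=\beta^2-x_{n+1}^2=Q(X)+l^2+N\tau-2l\rho .$$
Inequality \eqref{prod} reads $(Q(X)+l^2+N\tau)^2\le4l^2\rho^2$, so it implies $G\le0$. As $x_{n+1}\le0$ on $J^-(0)$, we obtain (ii).

For (iii), note that in the new coordinates the flow is still a continuous family of graphs with a common Lipschitz constant less than $1$, whereas $\beta=-|x|+O(1)$. Raise the flow by $\va>0$. If it meets the barrier, there is a first contact, at which $\tau=\sigma+t>\sigma$, $G=0$, $\nabla G=0$ and $\Box G\le0$. Put $k=l/\rho$. At the contact point $\nu$ is parallel to the ambient gradient of $G/2$, which is
$$W=\big((1-k)x_1,x',x_{n+1}\big),\qquad\hbox{with}\quad -Q(W)=\big((k-1)^2+4n\big)\tau .$$
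With $\mu=(k-1)^2/((k-1)^2+4n)$, it follows that
$$\tau|\nabla x_1|^2=\tau(1+\nu_1^2)=\tau+\mu x_1^2\ge\mu\rho^2 .$$
Hence, by \eqref{evo},
$$\Box G=N-2n-k+2k\,\frac{\tau|\nabla x_1|^2}{\rho^2}\ge2n+1-k+2k\mu .$$
This is positive if $k<2n+1$. It is also positive if $k\ge2n+1$, for then $\mu\ge1/2$. So there is no contact, and (iii) follows as $\va\to0$.
\end{proof}

The interior gradient estimates in \cite{E,LL} are used together with a bound on $H$, which is not available here. We localize instead with a conformal Killing field, of the type familiar from Morawetz's estimates for the wave equation. Write $v=(1-|Du|^2)^{-1/2}=-\ip\nu e$.

\begin{lemma}\label{grad}
Let $0<R<\rho$ and $0<\tau\le R^2/(4n)$. Let $u$ be a smooth solution of \eqref{mcf} on $\overline B_\rho\times[0,\tau]$ with $|u|\le\rho-R$. Then $\sqrt t\,v\le12\rho$ at every point where $|x|+|u|\le R/2$.
\end{lemma}

\begin{proof}
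Let $Z=(R^2-2nt-Q(X))e+2\ip XeX$ and $z=-\ip Z\nu$. Explicitly,
$$z=v\eta,\qquad \eta=R^2-2nt-\big(|x|^2+u^2-2u\,x\cdot Du\big).$$
The expression in parentheses lies between $(|x|-|u|)^2$ and $(|x|+|u|)^2$. Therefore $\eta\le R^2$ everywhere, $\eta\le0$ on $\partial B_\rho$, and $\eta\ge R^2/4$ where $|x|+|u|\le R/2$.

By \eqref{evo}, $\Box Z=-4e^\top$ is tangent to $M_t$. In an orthonormal tangent frame, the symmetric part of $\ip{\nabla_iZ}{e_j}$ is $-2u\delta_{ij}$. Thus, where $z>0$,
$$\Box z=-|A|^2z+2h_{ij}\ip{\nabla_iZ}{e_j}=-|A|^2z-4uH\le\frac{4n\rho^2}z ,$$
since $H^2\le n|A|^2$. The function $\psi=2\rho^2-u^2$ satisfies $\rho^2\le\psi\le2\rho^2$ and $\Box\psi=2(v^2-1)$.

Suppose that $\sqrt t\,z/\psi$ has a positive maximum; otherwise there is nothing to prove. At the maximum $t>0$, $|x|<\rho$ and $\nabla\log z=\nabla\log\psi$, so
$$0\le\frac1{2t}+\frac{\Box z}z-\frac{\Box\psi}\psi\le\frac1{2t}+\frac{4n\rho^2}{z^2}-\frac{v^2-1}{\rho^2}.$$
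At this point the number $y=tz^2/(\rho^2R^4)$ satisfies
$$y\le\frac{tv^2}{\rho^2}\le\frac t{\rho^2}+\frac12+\frac{4nt^2}{R^4y}\le1+\frac1y ,$$
whence $y\le2$. By the bounds on $\psi$, we have $\sqrt t\,z\le3\rho R^2$ everywhere, and the lemma follows.
\end{proof}

\section{Proof of Theorem 1.1}

\begin{lemma}\label{nec}
The trace $(a,b)$ of an entire flow $u$ is admissible.
\end{lemma}

\begin{proof}
By reflection it suffices to check (A1)--(A3) for $(a,b)$. Condition (A1) was verified in Section 2.

Assume the hypothesis of (A2), with $\alpha=a(\theta,s)>-\infty$. The set of times at which $a(\theta,\cdot)\ge\alpha$ is closed. Let $\sigma\in[s,t)$ belong to it. Then $b(\theta,\sigma)>\alpha$, so $b(\theta,\cdot)>\alpha$ on some interval $[\sigma,\sigma']$ with $\sigma<\sigma'\le t$. During this interval the whole hyperplane $x_{n+1}=\theta\cdot x+\alpha$ is below $V^+$. The reflected form of Lemma \ref{hyp}, with $y=x+r\theta$, gives
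$$u(x,\tau)\ge\theta\cdot x+\alpha+r-\sqrt{r^2+2n(\tau-\sigma)},\qquad\tau\in[\sigma,\sigma'].$$
Letting $r\to\infty$, we get $a(\theta,\cdot)\ge\alpha$ on $[\sigma,\sigma']$. This proves (A2).

Suppose that (A3) fails at some $x$ and $s<t$. After a translation, $x=0$ and $V^-(0,t)=a(\theta,t)=0$ for some $\theta$. The denominator $d(\tau)$ in \eqref{osg} is nonincreasing and $1/d$ is integrable, so $d>0$ on $[s,t)$. Choose $0<\delta_0<d(s)$ and put $\delta_k=2^{-k}\delta_0$. Let $s_0=s$, and for $k\ge1$ let $s_k$ be the first time in $[s,t]$ at which $V^-(0,\cdot)\ge-\delta_k$. Then $s_k\to t$. By \eqref{ray} there is $r_0\ge0$ with $u(r_0\theta,s)\le r_0-\delta_1$. Define
$$r_{k+1}=r_k+\rho_k,\qquad\rho_k=2n(s_{k+1}-s_k)/\delta_{k+1}.$$
We claim that $u(r_k\theta,s_k)\le r_k-\delta_{k+1}$ for all $k$. Suppose this holds for $k$. On $[s_k,s_{k+1})$ we have $V^-(r_k\theta,\cdot)\le r_k-\delta_{k+1}$. Lemma \ref{hyp} and the continuity of $u$ give
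$$u(r_{k+1}\theta,s_{k+1})\le r_k-\delta_{k+1}+\sqrt{\rho_k^2+\rho_k\delta_{k+1}}\le r_{k+1}-\delta_{k+2},$$
which proves the claim. For $k\ge1$ we have $d\le2\delta_{k+1}$ on $[s_k,s_{k+1}]$, so $\rho_k\le4n\int_{s_k}^{s_{k+1}}d\tau/d(\tau)$. Hence $r_k$ has a finite limit $r$, and $u(r\theta,t)\le r\le V^-(r\theta,t)$. This contradicts $u>V^-$.
\end{proof}

We turn to existence. Fix $u_0$ and $(a,b)$ as in Theorem \ref{T1}. We call a continuous function $u$ a {\sl weak solution} if it is 1-Lipschitz in $x$, satisfies $V^-\le u\le V^+$, and has the following two properties together with their reflected forms.

\begin{itemize}
\item[(W1)] If $u(y,s)\le c$, and $V^-(y,\cdot)\le c$ on $[s,t]$, then \eqref{hb} holds.
\item[(W2)] If $Q(q'-q)>0$, and $q,q'$ are below $u(\cdot,s)$ and below $V^+(\cdot,\tau)$ for all $\tau\in[s,t]$, then $K_{t-s}(q,q')$ is below $u(\cdot,t)$.
\end{itemize}

By a small vertical shift, it suffices to verify these properties when the inequalities in their hypotheses are strict. In particular, a locally uniform limit of weak solutions is a weak solution.

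We construct a weak solution by alternately flowing and truncating, in the spirit of Moreau's catching-up algorithm \cite{M}. For $k\ge2$ let $\lambda_k=1-1/k$ and $t_j=j/k$. For $0<t_j<T$ put
$$W^-_j(x)=\lambda_k\max_{[t_{j-1},t_j]}V^-(x,\cdot),\qquad W^+_j(x)=\lambda_k\min_{[t_{j-1},t_j]}V^+(x,\cdot).$$
These functions are convex and concave respectively, and each is $\lambda_k$-Lipschitz or identically infinite. Let $u_k(\cdot,0)=\lambda_ku_0$, let $u_k$ evolve by $S_t$ between consecutive times $t_j$, and set
\begin{equation}\label{scheme}
u_k(\cdot,t_j)=\min\big\{\max\{u_k(\cdot,t_j-),W_j^-\},\,W_j^+\big\}.
\end{equation}

\begin{lemma}\label{weak}
A subsequence of $(u_k)$ converges locally uniformly on $\R^n\times[0,T)$ to a weak solution $u$ with $u(\cdot,0)=u_0$.
\end{lemma}

\begin{proof}
Let $J\subset[0,T)$ be a compact interval on which $V^-(y,\cdot)<c$. For large $k$, semicontinuity gives $W_j^-(x)\le c+|x-y|$ whenever $t_j\in J$. An upper hyperboloid barrier with vertex $(y,c')$, $c'\ge c$, is therefore respected by \eqref{scheme}. It is also respected by $S_t$, because $\lambda_k<1$. So for large $k$ and all $s\le t$ in $J$,
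\begin{equation}\label{up}
u_k(x,t)\le\max\{c,u_k(y,s)\}+\sqrt{|x-y|^2+2n(t-s)} .
\end{equation}
In the same way, if $V^+(y,\cdot)>c$ on $J$, then
\begin{equation}\label{down}
u_k(x,t)\ge\min\{c,u_k(y,s)\}-\sqrt{|x-y|^2+2n(t-s)} .
\end{equation}
Taking $s=0$, we see that the $u_k$ are locally uniformly bounded.

Fix a point $(y,t_*)$ and $\va>0$. We claim that there are a number $c$ and a compact interval $J$, which is a neighborhood of $t_*$ in $[0,T)$ with $2n|J|\le\va^2$, such that
\begin{equation}\label{near}
V^-(y,\cdot)<c\le u_k(y,\cdot)+3\va\quad\hbox{on }J\hbox{ for large }k .
\end{equation}
If $V^-(y,t_*)=-\infty$, take $c$ very negative and $J$ small. Otherwise take $c=V^-(y,t_*)+\va$, and take $J$ so small that $V^-(y,\cdot)<c$ and $V^+(y,\cdot)>c-\va$ on $J$. If $t_*=0$, then $u_k(y,0)\ge c-2\va$ for large $k$. If $t_*>0$, condition (A3) provides $s<t_*$ in $J$ with $V^-(y,s)>c-2\va$. For large $k$ we then have $u_k(y,t_j)\ge c-2\va$ at the first $t_j>s$. In both cases \eqref{down} yields \eqref{near}, after shrinking $J$.

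By \eqref{up} and \eqref{near}, $u_k(y,t)\le u_k(y,s)+4\va$ for $s\le t$ in $J$ and large $k$. The symmetric argument gives $u_k(y,t)\ge u_k(y,s)-4\va$ for $s\le t$ near $t_*$. Since the $u_k$ are 1-Lipschitz in $x$, the Arzel\`a--Ascoli argument produces a subsequence converging locally uniformly to a continuous function $u$. From \eqref{near} and its counterpart we get $V^-\le u\le V^+$. Property (W1) and its reflection follow from \eqref{up} and \eqref{down}.

Let $q,q'$ satisfy the hypotheses of (W2) strictly. For large $k$ they are below $u_k(\cdot,s)$, and below $W_j^+$ for all $t_j\in[s,t]$. By concavity and Lemma \ref{two}(i), every $K_\tau(q,q')$ is below these $W_j^+$. So the statement that $K_{\tau-s}$ is below $u_k(\cdot,\tau)$ holds at $\tau=s$ and survives \eqref{scheme}. By Lemma \ref{two}(iii) it also survives the flow. This proves (W2), and its reflection is proved in the same way.
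\end{proof}

\begin{lemma}\label{tr}
This weak solution has trace $(a,b)$.
\end{lemma}

\begin{proof}
Since $u\ge V^-$, we have $a_u\ge a$. We claim that for $s\le t$,
\begin{equation}\label{mem}
a_u(\theta,t)\le\max\Big\{a_u(\theta,s),\ \max_{[s,t]}a(\theta,\cdot)\Big\}.
\end{equation}
Indeed, let $\alpha$ exceed the right side. By \eqref{rec} and \eqref{ray}, (W1) applies with $y=r\theta$ and $c=r+\alpha$ for large $r$. Letting $x\to\infty$ along the ray of $\theta$ in \eqref{hb}, we get $a_u(\theta,t)\le\alpha$.

Fix $(\theta,t)$. Let $\Sigma$ consist of $0$ and of the times $s\le t$ at which $b(\theta',s)<\infty$ for some $\theta'\ne\theta$. For $s\in\Sigma$ we have $a_u(\theta,s)=a(\theta,s)$. For $s=0$ this is a hypothesis, and otherwise both sides are $-\infty$ because $u\le V^+$. Let $s\in\Sigma$ tend to $s^*=\sup\Sigma$ in \eqref{mem}. By upper semicontinuity, $a_u(\theta,t)\le a(\theta,\sigma)$ for some $\sigma\in[s^*,t]$. Either $a(\theta,\sigma)=-\infty$, or, by \eqref{par} and the choice of $s^*$, condition (A2) applies on $[\sigma,t]$. In both cases $a_u(\theta,t)\le a(\theta,t)$. Reflection gives $b_u=b$.
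\end{proof}

The next lemma is the central step, and it uses the full strength of (A3).

\begin{lemma}\label{strict}
A weak solution $u$ with trace $(a,b)$ satisfies $V^-<u<V^+$ for $t>0$.
\end{lemma}

\begin{proof}
Suppose not. After a reflection and a translation, there are $t>0$ and $\theta$ with
$$u(0,t)=V^-(0,t)=a(\theta,t)=0 .$$
We work in the timelike plane spanned by $(\theta,0)$ and $e$, using the null coordinates
$$P(r,z)=r(\theta,1)+\tfrac z2(-\theta,1).$$
Here $Q(P(r,z))=-2rz$, and $P(r,z)\in J^-(P(r',z'))$ if $r\le r'$ and $z\le z'$. Since $u(0,t)=0$,
\begin{equation}\label{forb}
\hbox{no point }P(r,z)\hbox{ with }r,z>0\hbox{ is below }u(\cdot,t).
\end{equation}

As $b_u(\theta,t)=b(\theta,t)>0$, the reflection of \eqref{ray} gives $R>0$ such that $P(-R,0)$ is strictly below $u(\cdot,t)$. Set
$$m=20n,\qquad\Lambda=2NmR,\qquad\bar x=(\Lambda+1)\theta .$$
Then $V^-(\bar x,t)=\Lambda+1$, and $P(\Lambda,0)$ is strictly below $V^+(\cdot,t)$ by (A1). Choose $h\in(0,1]$ and $s\in[0,t)$, with $t-s\le2Rh$, such that for all $\sigma\in[s,t]$ the point $P(-R,h)$ is below $u(\cdot,\sigma)$ and the point $P(\Lambda,h)$ is below $V^+(\cdot,\sigma)$.

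\medskip
{\sl Claim. Let $\sigma\in[s,t]$, $r\le0$ and $0<m\delta\le h$. Suppose that $P(r,m\delta)$ is below $u(\cdot,\sigma)$ and that $V^-(\bar x,\sigma)\ge V^-(\bar x,t)-\delta$. Then $P\big(r+\frac\tau{m\delta},\delta\big)$ is below $u(\cdot,\sigma+\tau)$ whenever $0\le\tau\le\min\{2mR\delta,\,t-\sigma\}$.}
\medskip

To prove this, put $\rho=\tau/(m\delta)\le2R$ and
$$q=P(r,m\delta),\qquad q'=P(r+\Lambda,-\delta),\qquad X=P(r+\rho,\delta).$$
The point $(\bar x,\Lambda+1-\delta)=P(\Lambda+1-\delta/2,-\delta)$ is below $u(\cdot,\sigma)$, and hence so is $q'$. Both $q$ and $q'$ lie in $J^-(P(\Lambda,h))$. Thus (W2) applies on $[\sigma,\sigma+\tau]$. The point $X$ lies in the past cone of the midpoint $P(r+\Lambda/2,(m-1)\delta/2)$, and
$$Q(q'-q)=2(m+1)\Lambda\delta,\qquad0\le Q(X-q)\le2\tau,\qquad0\le Q(X-q')\le4\Lambda\delta .$$
Since $N\tau\le\Lambda\delta$, the left side of \eqref{prod} is at most $5(N+2)\tau\Lambda\delta\le2m\tau\Lambda\delta$. So $X\in K_\tau(q,q')$, and the claim is proved.

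Now let $\delta_k=h/m^{k+1}$ for $k\ge0$, and let $s_k$ be the first time in $[s,t]$ at which $V^-(\bar x,\cdot)\ge V^-(\bar x,t)-\delta_k$. Suppose that $t-s_k\ge2mR\delta_k$ for some $k$. Apply the claim with $\sigma=s_k$, $r=-R$, $\tau=t-s_k$ and $\delta=\tau/(2mR)$, noting that $\delta_k\le\delta\le h/m$. It shows that $P(R,\delta)$ is below $u(\cdot,t)$, contrary to \eqref{forb}. Hence
$$t-s_k<2mR\delta_k\quad\hbox{for all }k ,$$
and in particular $s_k\to t$.

Define $r_0=-R$ and $r_{k+1}=r_k+(s_{k+1}-s_k)/(m\delta_k)$. We show by induction that $r_k\le0$ and that $P(r_k,m\delta_k)$ is below $u(\cdot,s_k)$. This holds for $k=0$. If it holds for $k$, apply the claim with $\sigma=s_k$, $r=r_k$ and $\delta=\delta_k$. Taking $\tau=s_{k+1}-s_k$, we see that $P(r_{k+1},m\delta_{k+1})$ is below $u(\cdot,s_{k+1})$. Taking $\tau=t-s_k$ and using \eqref{forb}, we see that $r_{k+1}\le r_k+(t-s_k)/(m\delta_k)\le0$. The induction is complete.

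For $\tau<s_k$ the denominator in \eqref{osg} at the point $\bar x$ exceeds $\delta_k$. The integral is therefore at most
$$\frac{s_0-s}{\delta_0}+\sum_{k\ge0}\frac{s_{k+1}-s_k}{\delta_{k+1}}=\frac{s_0-s}{\delta_0}+m^2\sum_{k\ge0}(r_{k+1}-r_k)\le\frac{s_0-s}{\delta_0}+m^2R .$$
This contradicts (A3).
\end{proof}

\begin{lemma}\label{smooth}
Let $I$ be an open interval, and let $u$ be continuous on $\R^n\times I$ and 1-Lipschitz in $x$, with $V_u^-<u<V_u^+$. Suppose that $u$ is a locally uniform limit of functions $w_k$ which, on any given compact cylinder, are smooth solutions of \eqref{mcf} for large $k$. Then $u$ is an entire flow and the convergence is locally smooth.
\end{lemma}

\begin{proof}
By translation it suffices to work near a point $(0,t)$ with $u(0,t)=0$. By \eqref{dini} and its reflection, there is $\rho$ with $\max_{\overline B_\rho}|u(\cdot,t)|<\rho$. For small $R$ and $\tau\le R^2/(4n)$, and for large $k$, we then have $|w_k|\le\rho-R$ on $\overline B_\rho\times[t-\tau/2,t+\tau/2]$. Lemma \ref{grad} gives $|Dw_k|\le\lambda<1$ on a fixed neighborhood of $(0,t)$, with $\lambda$ independent of $k$. The classical interior estimates finish the proof.
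\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Admissibility is Lemma \ref{nec}. Uniqueness and monotonicity follow from Lemma \ref{comp} with equal time intervals. For existence, take $u$ from Lemma \ref{weak}. By Lemmas \ref{tr} and \ref{strict}, it has trace $(a,b)$, and the lower semicontinuous functions $u-V^-$ and $V^+-u$ have positive lower bounds on each compact cylinder in $\R^n\times(0,T)$. On such a cylinder the truncation \eqref{scheme} therefore changes nothing when $k$ is large. Since $S_tf$ is smooth up to $t=0$ where $f$ is smooth, $u_k$ is a smooth solution there, across the times $t_j$ as well. By Lemma \ref{smooth}, $u$ is an entire flow.
\end{proof}

By uniqueness, the proof also shows the following. Every entire flow on $[0,T)$ is a weak solution for its own trace, and for $t>0$ it is the locally smooth limit of a subsequence of the corresponding functions $u_k$.

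\section{Proof of Theorem 1.2}

The last equation in \eqref{evo} has a favorable sign, which underlies the convexity arguments in \cite{T,D,SX,A}. The maximum principle cannot be applied to it directly on a general entire flow, since the slices may be incomplete and have unbounded curvature. We apply it to the approximations $u_k$ instead. Let $\kappa[f]$ denote the least principal curvature of the graph of $f$.

\begin{lemma}\label{curv}
Let $f$ be $\lambda$-Lipschitz with $\lambda<1$. Then $\kappa[S_tf]\ge-1/\sqrt{2t}$ for $t>0$.

Suppose in addition that $f$ has bounded derivatives of every positive order, and that $\kappa[f]\ge-1/\sqrt{2s}$ for some $s>0$. Let $g$ be convex and $\lambda$-Lipschitz, or $g\equiv-\infty$. Then
$$\kappa\big[S_t\max\{f,g\}\big]\ge-1/\sqrt{2(s+t)}\qquad\hbox{for }t>0 .$$
\end{lemma}

\begin{proof}
We begin with the second assertion for $g\equiv-\infty$. The function $\mu=-\kappa[S_tf]$ is bounded and continuous. By \eqref{evo}, it satisfies $\Box\mu\le-|A|^2\mu\le-\mu^3$ in the viscosity sense where it is positive. In graph coordinates $\Box=\partial_t-g^{ij}\partial_i\partial_j$, where $g^{ij}$ are the coefficients in \eqref{mcf}, and these are bounded. The maximum principle on $\R^n$ gives $\mu\le1/\sqrt{2(s+t)}$. Applying this to $S_\va f$, with $s$ small enough, and letting $\va\to0$, we obtain the first assertion.

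Now let $g$ be finite, and put $k=1/\sqrt{2s}$. The condition $\kappa[f]\ge-k$ means that for every unit vector $\xi\in\R^n$,
$$f_{\xi\xi}\ge-k\,\Gamma(Df),\qquad\hbox{where}\quad\Gamma(p)=\sqrt{1-|p|^2}\,\big(1-(p\cdot\xi)^2\big).$$
On the ball $|p|\le\lambda$ the Hessian of $\Gamma$ is bounded, and its restriction to $\xi^\perp$ is uniformly negative definite. So $\Gamma(p)-C(p\cdot\xi)^2$ is concave on this ball for some $C=C(n,\lambda)>0$.

Let $g^\va$ be the mollification of $g$ at scale $\va$, and set
$$F=\va\log\big(\exp(f/\va)+\exp(g^\va/\va)\big),\qquad\omega=\exp\big((f-F)/\va\big)\in(0,1).$$
Then $DF=\omega Df+(1-\omega)Dg^\va$. Thus $F$ is $\lambda$-Lipschitz, and it has bounded derivatives of every positive order. With $B=\omega(1-\omega)(f_\xi-g^\va_\xi)^2$, the convexity of $g^\va$ gives
\begin{align*}
F_{\xi\xi}&=\omega f_{\xi\xi}+(1-\omega)g^\va_{\xi\xi}+B/\va\\
&\ge-k\big(\omega\Gamma(Df)+(1-\omega)\Gamma(Dg^\va)\big)+B/\va\\
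&\ge-k\,\Gamma(DF)+(1/\va-kC)B .
\end{align*}
For small $\va$ we therefore have $\kappa[F]\ge-k$, and so $\kappa[S_tF]\ge-1/\sqrt{2(s+t)}$. As $\va\to0$, $F$ tends uniformly to $\max\{f,g\}$. By Lemma \ref{comp} and the interior estimates, $S_tF$ tends to $S_t\max\{f,g\}$ locally smoothly for $t>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Write $(a,b)$ for the trace of $u$.

(i) Here $V^+$ is independent of $t$, so $W_j^-\le W_j^+=\lambda_kV^+$. The inequality $u_k\le\lambda_kV^+$ holds initially. It is preserved by $S_t$, because $\lambda_kV^+$ is an infimum of stationary affine solutions. Hence \eqref{scheme} reduces to taking the maximum with $W_j^-$. By Lemma \ref{curv} and induction on $j$, we have $\kappa[u_k(\cdot,t)]\ge-1/\sqrt{2t}$ whenever $t$ is not one of the $t_j$. The estimate passes to the locally smooth limit $u$.

(ii) If no $M_t$ lies below a null hyperplane, then $b\equiv+\infty$. Applying (i) from initial times tending to $-\infty$, we find that every $M_t$ is convex. Convexity implies $H\ge0$. It remains to show that $H\ge0$ implies $b\equiv+\infty$.

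We use the following observation. A convex acausal function $f$ cannot lie below a null hyperplane, since $f-\theta\cdot x$ would then be convex and bounded above, hence constant.

Let $H\ge0$, so that $u$, $a$ and $b$ are nondecreasing in $t$. Suppose that $b(\theta,t_1)<\infty$. Then $b(\theta,t)<\infty$ for all $t\le t_1$, and there are two cases.

In the first case, $a(\cdot,t_2)\equiv-\infty$ for some $t_2\le t_1$. The same then holds at all earlier times. By the reflected form of (i), $u(\cdot,t)$ is concave for $t<t_2$. Since $H\ge0$, it is affine, contrary to the observation.

In the second case, $a(\cdot,t)\not\equiv-\infty$ for every $t\le t_1$. By \eqref{par}, both $a(\cdot,t)$ and $b(\cdot,t)$ are then finite at $\theta$ and nowhere else. Condition (A2) for $(-b,-a)$ shows that $b(\theta,\cdot)$ is nonincreasing on $(-\infty,t_1]$, so it is constant there. By (i), $u(\cdot,t)$ is convex for $t<t_1$, again contrary to the observation.

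(iii) Let the graph of $f$ translate with velocity $(E',E_{n+1})$. Then $u(x,t)=f(x-tE')+tE_{n+1}$ is an ancient entire flow. Its trace is obtained from that of $f$ by adding $t(E_{n+1}-\theta\cdot E')$ to both components. If $b\equiv+\infty$, then $f$ is convex by (ii). If $a\equiv-\infty$, then $f$ is concave. Otherwise, by \eqref{par}, $a$ and $b$ are finite in a single common direction $\theta$. By (A2), $a(\theta,\cdot)$ is nondecreasing and $b(\theta,\cdot)$ is nonincreasing. Hence $E_{n+1}=\theta\cdot E'$, and $b$ is independent of $t$. Now (i) shows that $f$ is convex, which the observation rules out. Finally, a solution of \eqref{sol} has $H>0$, so it is not concave.
\end{proof}

\section{Proof of Theorem 1.3}

In this section $\tau=8n/c^2$ and $d=\sqrt{2n\tau}$, so that $c\tau=2d$.

\begin{lemma}\label{forget}
Let $u$ and $w$ be entire flows on $[s,T)$ with $b_u=b_w\equiv+\infty$ and $a_u\le a_w$. Suppose that $a_w-ct$ is nondecreasing in $t$, and that $u\le V_u^-+2d$ at time $s$. Then
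$$u(\cdot,t)\le w(\cdot,t)+\tau\sqrt{2n/(t-s)}\qquad\hbox{for }s+\tau<t<T .$$
\end{lemma}

\begin{proof}
We have $u(\cdot,s)\le V_w^-(\cdot,s)+c\tau\le V^-_w(\cdot,s+\tau)\le w(\cdot,s+\tau)$. Apply Lemma \ref{comp} to $u$ on $[s,t]$ and $w$ on $[s+\tau,t]$. Its hypothesis on the traces holds because $\phi(\sigma)\ge\sigma$.
\end{proof}

As initial data we use level sets of the cosmological time; compare \cite{BSS}.

\begin{lemma}\label{init}
Let $\alpha:S^{n-1}\to[-\infty,\infty)$ be upper semicontinuous and finite at two or more points, and let $V(x)=\max_\theta(\theta\cdot x+\alpha(\theta))$. Then
$$f(x)=\inf_y\big(V(y)+\sqrt{d^2+|x-y|^2}\big)$$
is acausal, has trace $(\alpha,+\infty)$, and satisfies $V<f\le V+d$.
\end{lemma}

\begin{proof}
The function $f$ is convex and 1-Lipschitz, and $V\le f\le V+d$. Exchanging two infima and using \eqref{rec} and \eqref{ray}, we get $a_f=a_V=\alpha$. Given $x$, let $\theta$ attain the maximum in $V(x)$, and choose $\theta'\ne\theta$ with $\alpha(\theta')$ finite. For $p=(1-\va)\theta+\va\theta'$ we have $V(y)\ge V(x)+p\cdot(y-x)-C\va$, with $C$ independent of $y$ and $\va$. Hence, for small $\va>0$,
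$$f(x)\ge V(x)-C\va+d\sqrt{1-|p|^2}=V(x)-C\va+d\,|\theta-\theta'|\sqrt{\va(1-\va)}>V(x).$$
Suppose that the graph of $f$ contains a null segment with direction $(\theta,1)$. At an interior point $x$ of its projection, every subgradient of $f$ equals $\theta$. Then $f(x)=\theta\cdot x+a_f(\theta)\le V(x)$, which is false. So $f$ is acausal, and $b_f\equiv+\infty$ by the observation in Section 4.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $U$ be an ancient entire flow with $U_t\ge c$. Then $a_U-ct$ is nondecreasing. By Theorem \ref{T2}(ii) we have $b_U\equiv+\infty$, and by Lemma \ref{nec} the trace is admissible. Lemma \ref{hyp} on $[t-\tau,t]$ gives
$$U(y,t)\le\max\{U(y,t)-2d,\ V_U^-(y,t)\}+d ,$$
and therefore $U\le V_U^-+d$. Since $b_U\equiv+\infty$, each $a_U(\cdot,t)$ must be finite at two or more points. Lemma \ref{forget}, with $s\to-\infty$, shows that $a_U$ determines $U$.

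Conversely, let $a$ be as in the theorem. For $s<T$, let $u^s$ be the entire flow on $[s,T)$ with trace $(a,+\infty)$ whose initial value is given by Lemma \ref{init} with $\alpha=a(\cdot,s)$. We claim that
$$u^s\le V^-+2d .$$
For $t\le s+\tau$ this follows from Lemma \ref{hyp}. If it holds at time $t-\tau$, then $u^s(\cdot,t-\tau)\le V^-(\cdot,t)$, and Lemma \ref{hyp} gives it at time $t$. This proves the claim.

By Lemma \ref{forget}, for $s'<s$ and $t>s+\tau$ we have
$$|u^s(\cdot,t)-u^{s'}(\cdot,t)|\le\tau\sqrt{2n/(t-s)} .$$
Thus $u^s$ converges as $s\to-\infty$, uniformly in $x$ and locally uniformly in $t$. The limit $U$ has trace $(a,+\infty)$, satisfies $U\le V^-+2d$, and is a weak solution on every interval $[s,T)$. By Lemmas \ref{strict} and \ref{smooth}, it is an entire flow. For $h>0$, apply Lemma \ref{forget} to the flows $U(\cdot,t-h)+ch$ and $U$, and let $s\to-\infty$. This gives $U(\cdot,t-h)+ch\le U(\cdot,t)$, so $U_t\ge c$.

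Finally, let $u$ be as in the last part of the theorem, and put $\sigma=m/c$. Then $U(\cdot,-\sigma)\le u(\cdot,0)\le U(\cdot,\sigma)$. By Lemma \ref{comp}, compare $u$ on $[0,t]$ with $U$ on $[\sigma,t]$, and $U$ on $[-\sigma,t]$ with $u$ on $[0,t]$. Since $|\sqrt{t\pm\sigma}-\sqrt t\,|\le\sigma/\sqrt t$, we obtain \eqref{rate}.
\end{proof}

\end{document}
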